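\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathcal F}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sign}{sign}

\title{Distorting Hilbert Space with Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short combinatorial proof of the theorem of Odell and Schlumprecht
that Hilbert space is arbitrarily distortable. It yields the strong form of
their theorem: $\ell_p$ is sequentially arbitrarily distortable for every
$1<p<\infty$. The proof studies the least mean depth at which a probability
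vector can be stored in a forest with a given number of trees. It is
self-contained and uses no auxiliary Banach space and no factorization
theorem.
\end{abstract}

\section{Introduction}

Let $X$ be an infinite dimensional Banach space and let $\lambda>1$. An
equivalent norm $\|\cdot\|'$ on $X$ is a \emph{$\lambda$-distortion} if every
subspace of $X$ contains vectors $y,z$ with
\begin{equation}\label{eq:dist}
\|y\|=\|z\|=1\qquad\text{and}\qquad \|y\|'>\lambda\|z\|'.
\end{equation}
(Subspaces are always closed and infinite dimensional.) One calls $X$
\emph{distortable} if it has a $\lambda$-distortion for some $\lambda>1$, and
\emph{arbitrarily distortable} if it has one for each $\lambda>1$. Neither
$c_0$ nor $\ell_1$ is distortable, by a theorem of James \cite{Ja}. Milman's
work \cite{Mi} and Tsirelson's example \cite{Ts} showed that distortable
spaces exist, and Schlumprecht \cite{Sc} built the first arbitrarily
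distortable space, $S$. Odell and Schlumprecht \cite{OS1,OS} then settled the
case of Hilbert space. The purpose of this paper is to give an elementary
proof of their theorem.

\begin{theorem}[Odell and Schlumprecht]\label{thm:main}
Let $1<p<\infty$. Then $\ell_p$ is arbitrarily distortable. Moreover, there are
numbers $\varepsilon_k\downarrow0$ and equivalent norms
$\|\cdot\|_{(k)}\le\|\cdot\|$ on $\ell_p$ such that, for each $k$, every
subspace contains a vector $y$ with
\[
\|y\|\le2,\qquad \|y\|_{(k)}=1,\qquad
\|y\|_{(l)}\le\varepsilon_{\min(k,l)}\quad\text{for all }l\ne k.
\]
\end{theorem}

The second assertion contains \cite[Theorem 3.2]{OS}, which says that $\ell_p$
is \emph{sequentially arbitrarily distortable}. A known coding argument,
included at the end for completeness, then gives \cite[Theorem 1.2]{OS}.

\begin{theorem}[Odell and Schlumprecht]\label{thm:summing}
Let $1<p<\infty$, $n\in\N$ and $\varepsilon>0$. For a suitable equivalent norm
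$\|\cdot\|'$ on $\ell_p$, every block basis has successive blocks
$z_1,\dots,z_n$ such that, for all scalars $a_i$,
\[
(1-\varepsilon)\max_{l\le n}\Big|\sum_{i\le l}a_i\Big|
\le\Big\|\sum_{i\le n}a_iz_i\Big\|'
\le(1+\varepsilon)\max_{l\le n}\Big|\sum_{i\le l}a_i\Big|.
\]
\end{theorem}

A subset of the unit sphere is \emph{asymptotic} if it lies at distance zero
from every subspace. As in \cite{OS}, the Mazur map reduces
Theorem~\ref{thm:main} to finding a sequence of asymptotic sets in $\ell_1$
such that vectors from different sets are nearly disjoint.

Odell and Schlumprecht obtain these sets, by an argument they attribute to
Maurey, as pointwise products of vectors in $S$ and functionals in $S^*$.
Near disjointness rests on the estimates for rapidly increasing sequences in
$S$ proved in \cite{Sc,GM}. To show that the sets are asymptotic, they maximize
an entropy function over the ball of $S^*$, prove that near maximizers are
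close to the maximizer, and use Lozanovskii's factorization. The later accounts
and extensions known to us, such as \cite[Chapter 13]{BL} and \cite{Ma}, keep
to this route. The hope for a purely combinatorial solution is recorded in
\cite{BRHK}.

In Section 2 we construct the sets directly. Store the support of a probability
vector $h$ in a forest in which a vertex labelled $a$ has at most $a$ children,
and let $D_r(h)$ be the least mean depth attainable with $r$ trees. If $h$ is
supported beyond $n$, then using $n$ trees in place of one saves at most one
unit of depth, because the $n$ trees can be hung from a new root. Our $n$th set
consists of those $h$ for which almost the whole unit is saved, and almost none
of it is saved until $r$ is comparable to $n$. Two such vectors, with very
different values of $n$, are separated by comparing their optimal depths
coordinate by coordinate. That the sets are asymptotic follows from one counting
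inequality, used twice. Section 3 passes to $\ell_p$ by H\"older's inequality.

Several ideas come from earlier work. The branching rule is that of
Tsirelson's space \cite{Ts,FJ}, in Johnson's modified form \cite{Jo}, where the
pieces need not be successive. Lemma~\ref{lem:lower} is modelled on the usual
upper estimates in Tsirelson's space. Mean depth is a discrete substitute for
the entropy of \cite{OS}, since $\sum_jh(j)\log\theta^{d(j)}$ is a multiple of
$\sum_jh(j)d(j)$. (It is mentioned in \cite{OS} that the first proof of
distortability also used a space of Tsirelson type.) Lemma~\ref{lem:flat} is
James's blocking argument \cite{Ja}, in the additive form it takes in Maurey's
argument \cite[Sublemma 3.6]{OS}. The final averaging imitates Schlumprecht's
rapidly increasing sequences \cite{Sc}. The new point is to work only with
integer valued depths, for which the minimum of two forests is again a forest.
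Proposition~\ref{prop:exchange} then replaces factorization and the stability
of maximizers, and the estimates in $S$ are no longer needed.

Scalars are real and $\N=\{1,2,\dots\}$. Block bases are taken with respect to
the unit vector basis. For a sequence $x$, both $|x|$ and its powers are formed
coordinatewise. We write $n<x$ if $n<\min\supp x$, and $x<y$ if
$\max\supp x<\min\supp y$. The set of finitely supported probability vectors on
$\N$ is denoted by $P$, and $h(E)=\sum_{j\in E}h(j)$ for $h\in P$ and
$E\subseteq\N$.

\section{Nearly disjoint sets of probability vectors}

This section is devoted to the following theorem.

\begin{theorem}\label{thm:sets}
There are sets $B_n\subseteq P$, $n\in\N$, with these two properties.
\begin{enumerate}
\item[\rm(a)] For each $n$, every sequence $u_1<u_2<\cdots$ in $P$ has a convex
combination in $B_n$.
\item[\rm(b)] If $h\in B_n$, $g\in B_m$ and $n<m$, then $\N$ can be partitioned
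into sets $U,V$ with
\[
h(U)\le\frac3n\qquad\text{and}\qquad g(V)\le\frac{n+2}m.
\]
\end{enumerate}
\end{theorem}

We identify a forest with its depth function $d:\N\to\{0,1,2,\dots,\infty\}$,
where $d(j)=\infty$ means that $j$ is not stored. For any such function and any
$a\in\N$, put
\[
(T_ad)(j)=
\begin{cases}
\infty,&j<a,\\
0,&j=a,\\
1+d(j),&j>a.
\end{cases}
\]
Thus $T_a$ hangs $d$ from a new root labelled $a$ and forgets the integers less
than $a$.

\begin{definition}\label{def:trees}
The \emph{trees} form the smallest class of functions with the following
property: if $a\in\N$ and $d$ is the pointwise minimum of at most $a$ trees,
then $T_ad$ is a tree. The minimum of the empty family is the constant
$\infty$, and this starts the recursion. We write $\F_n$ for the set of
pointwise minima of at most $n$ trees.
\end{definition}

So the trees are exactly the functions $T_ad$ with $a\in\N$ and $d\in\F_a$.
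Also, $\min(d,e)\in\F_{n+m}$ whenever $d\in\F_n$ and $e\in\F_m$. For a finitely
supported $h\ge0$ let
\[
\langle h,d\rangle=\sum_{j\in\supp h}h(j)d(j),\qquad
D_n(h)=\min_{d\in\F_n}\langle h,d\rangle .
\]
If $\supp h=\{a_1<\dots<a_t\}$, the tree $T_{a_1}\cdots T_{a_t}\infty$ is finite
on $\supp h$, so $D_n(h)<\infty$. The minimum is attained because
$\langle h,d\rangle$ takes only finitely many values below any bound. A
minimizer $d\in\F_n$ will be called \emph{optimal} for $h$.

Each $D_n$ is positively homogeneous, and $D_1\ge D_2\ge\cdots$. Furthermore,
\begin{align}
D_n(h_1+\dots+h_n)&\le D_1(h_1)+\dots+D_1(h_n),\label{eq:split}\\
D_1(h)&\le D_n(h)+1\qquad\text{if $h\in P$ and $n<h$}.\label{eq:root}
\end{align}
For \eqref{eq:split}, take the minimum of optimal trees for $h_1,\dots,h_n$. For
\eqref{eq:root}, apply $T_n$ to an optimal $d\in\F_n$.

The sets in Theorem~\ref{thm:sets} are
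\begin{equation}\label{eq:B}
B_n=\Big\{h\in P:\ n<h,\quad
D_r(h)\ge D_n(h)+1-\frac{r+1}n\ \text{ for }1\le r\le n\Big\}.
\end{equation}
On most of a vector in $B_n$, a forest with few trees is strictly deeper than
an optimal forest with $n$ trees. This will give (b).

\begin{proposition}\label{prop:exchange}
Let $h\in B_n$ and let $d\in\F_n$ be optimal for $h$. Then, for all $r\in\N$ and
$e\in\F_r$,
\[
h(\{e\le d\})\le\frac{r+2}n.
\]
\end{proposition}

\begin{proof}
We may assume $r+1\le n$, since otherwise the bound exceeds $1$. The function
$\min(e,T_nd)$ belongs to $\F_{r+1}$. On $\supp h$ it is at most $d+1$, and it
is at most $d$ wherever $e\le d$. Hence
\[
D_{r+1}(h)\le D_n(h)+1-h(\{e\le d\}).
\]
By \eqref{eq:B}, the left side is at least $D_n(h)+1-(r+2)/n$.
\end{proof}

Part (a) needs two lemmas. The first expresses the fact that $r$ roots can
serve at most $r$ successive blocks. Every other block pays one unit of depth.

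\begin{lemma}\label{lem:lower}
Let $1<h_1<\dots<h_M$ be in $P$. Put $s_0=1$ and $s_i=\max\supp h_i$. Then, for
every $r\in\N$,
\[
D_r(h_1+\dots+h_M)\ge M-r+\sum_{i=1}^MD_{rs_{i-1}}(h_i).
\]
\end{lemma}

\begin{proof}
Let $d\in\F_r$. Write $d$ as the minimum of at most $r$ trees $T_{a_\nu}d_\nu$,
with $d_\nu\in\F_{a_\nu}$. Since $\F_r\subseteq\F_{rs_{i-1}}$, we have
$\langle h_i,d\rangle\ge D_{rs_{i-1}}(h_i)$ for every $i$.

For at least $M-r$ values of $i$, the interval $(s_{i-1},s_i]$ contains no
$a_\nu$. Fix such an $i$. On $\supp h_i$, the trees with $a_\nu>s_i$ are
infinite, and those with $a_\nu\le s_{i-1}$ equal $1+d_\nu$. So $d=1+e$ on
$\supp h_i$, where
\[
e=\min\{d_\nu:a_\nu\le s_{i-1}\}\in\F_{rs_{i-1}}.
\]
For these $i$ we therefore have
$\langle h_i,d\rangle\ge1+D_{rs_{i-1}}(h_i)$. Now sum over all $i$.
\end{proof}

The second lemma produces vectors for which $N$ trees are hardly better than
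one.

\begin{lemma}\label{lem:flat}
For each $N\in\N$, every sequence $u_1<u_2<\cdots$ in $P$ has a convex
combination $h$ with
\[
D_1(h)\le D_N(h)+\frac1N.
\]
\end{lemma}

\begin{proof}
Put $M=2N^2$, $K=2N$ and $L=M^K$. After passing to a subsequence, we have
$L<u_1$ and $N\max\supp u_i<u_{i+1}$ for all $i$. For $0\le k\le K$, cut
$u_1,\dots,u_L$ into consecutive groups of $M^k$ terms and average each group.
Call these averages the vectors of level $k$, and let $c_k$ be the mean of $D_1$
over them. The only vector of level $K$ is $u=(u_1+\dots+u_L)/L$, so
\eqref{eq:root} and \eqref{eq:split} give
\begin{equation}\label{eq:total}
c_K=D_1(u)\le D_L(u)+1\le c_0+1.
\end{equation}

A vector $h$ of level $k+1$ is the average of vectors $h_1<\dots<h_M$ of level
$k$. In the notation of Lemma~\ref{lem:lower}, we have $Ns_{i-1}<h_i$ for each
$i$ (for $i=1$, because $N\le L$). Thus $D_{Ns_{i-1}}(h_i)\ge D_1(h_i)-1$ by
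\eqref{eq:root}, and Lemma~\ref{lem:lower} with $r=N$ yields
\[
D_N(h)\ge\frac1M\sum_{i=1}^MD_1(h_i)-\frac NM
=\frac1M\sum_{i=1}^MD_1(h_i)-\frac1{2N}.
\]
If every such $h$ satisfied $D_1(h)>D_N(h)+1/N$, we would get
$c_{k+1}>c_k+1/(2N)$ for all $k<K$. Then $c_K>c_0+1$, contrary to
\eqref{eq:total}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sets}]
(a) Put $s_0=1$. For $i=1,\dots,n$ in turn, apply Lemma~\ref{lem:flat} with
$N=ns_{i-1}$ to a tail of the given sequence supported beyond $N$. Call the
resulting vector $h_i$, and put $s_i=\max\supp h_i$. Then $n<h_1<\dots<h_n$, and
for $r\le n$,
\[
D_{rs_{i-1}}(h_i)\ge D_{ns_{i-1}}(h_i)\ge D_1(h_i)-\frac1n.
\]
Let $h=(h_1+\dots+h_n)/n$. By Lemma~\ref{lem:lower} and \eqref{eq:split},
\[
nD_r(h)\ge n-r-1+\sum_{i=1}^nD_1(h_i)\ge n-r-1+nD_n(h)
\qquad(1\le r\le n).
\]
So $h\in B_n$.

(b) Let $d\in\F_n$ be optimal for $h$ and let $e\in\F_m$ be optimal for $g$. Put
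\[
U=\{T_me\le d\},\qquad V=\N\setminus U.
\]
Since $T_me\in\F_1$, Proposition~\ref{prop:exchange} gives $h(U)\le3/n$. If
$j\in V\cap\supp g$, then $j>m$, so $d(j)<1+e(j)$. Depths are integers, and
hence $d(j)\le e(j)$. Proposition~\ref{prop:exchange}, applied this time to $g$,
gives $g(V)\le g(\{d\le e\})\le(n+2)/m$.
\end{proof}

\section{$\ell_p$ is arbitrarily distortable}

Fix $1<p<\infty$, let $1/p+1/q=1$, and identify $\ell_p^*$ with $\ell_q$. For
$k\in\N$ put
\[
C_k=\{x\in\ell_p:|x|^p\in B_{k!}\},\qquad
C_k^*=\{f\in\ell_q:|f|^q\in B_{k!}\},
\]
and let $\delta_k=(3/k)^{1/p}+(3/k)^{1/q}$. Both sets consist of unit vectors,
and $1/k\le\delta_k\downarrow0$.

\begin{proposition}\label{prop:system}
The sets $C_k$ and $C_k^*$ have the following properties.
\begin{enumerate}
\item[\rm(a)] $C_k$ meets the linear span of every block basis, and $C_k$ is
asymptotic.
\item[\rm(b)] For each $x\in C_k$ there is $f\in C_k^*$ with $f(x)=1$.
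\item[\rm(c)] If $x\in C_k$, $f\in C_l^*$ and $k\ne l$, then
$|f(x)|\le\delta_{\min(k,l)}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Let $(v_i)$ be a normalized block basis. By Theorem~\ref{thm:sets}(a), some
convex combination $\sum t_i|v_i|^p$ lies in $B_{k!}$. Then
$x=\sum t_i^{1/p}v_i\in C_k$.

Now let $Y$ be a subspace and let $\eta>0$. There are unit vectors in $Y$
vanishing on any given initial segment of $\N$. Truncating and normalizing such
vectors, we obtain $y_i\in Y$ and a normalized block basis $(v_i)$ with
$\sum\|y_i-v_i\|<\eta$. The vector $x$ above is then within $\eta$ of
$\sum t_i^{1/p}y_i\in Y$.

(b) Take $f=\sign(x)|x|^{p-1}$.

(c) Let $\kappa=\min(k,l)$, $n=\kappa!$ and $m=\max(k,l)!$. Both $3/n$ and
$(n+2)/m$ are at most $3/\kappa$. By Theorem~\ref{thm:sets}(b), $\N$ splits into
two sets such that $|x|^p$ has mass at most $3/\kappa$ on one and $|f|^q$ has
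mass at most $3/\kappa$ on the other. Apply H\"older's inequality on each set.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\varepsilon_k=2\delta_k$ and define
\[
\|x\|_{(k)}=\max\Big\{\frac{\|x\|}k,\ \sup_{f\in C_k^*}|f(x)|\Big\}.
\]
Then $\|x\|/k\le\|x\|_{(k)}\le\|x\|$. By Proposition~\ref{prop:system}, each
$x\in C_k$ satisfies $\|x\|_{(k)}=1$ and $\|x\|_{(l)}\le\delta_{\min(k,l)}$ for
$l\ne k$.

Given a subspace $Y$, choose $z\in Y$ within $1/(3k)$ of some $x\in C_k$. Since
$1/k\le\delta_{\min(k,l)}$,
\[
\|z\|\le\tfrac43,\qquad\|z\|_{(k)}\ge\tfrac23,\qquad
\|z\|_{(l)}\le\tfrac43\delta_{\min(k,l)}\quad(l\ne k).
\]
So $y=z/\|z\|_{(k)}$ has the required properties.

Finally, let $y,y'\in Y$ be the vectors obtained for $k$ and $k+1$. Then
$\|y\|_{(k)}/\|y\|\ge1/2$. Since $\|y'\|\ge\|y'\|_{(k+1)}=1$, we also have
$\|y'\|_{(k)}/\|y'\|\le\varepsilon_k$. Hence $\|\cdot\|_{(k)}$ satisfies
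\eqref{eq:dist} as soon as $2\varepsilon_k<1/\lambda$.
\end{proof}

The remaining deduction is not new. It uses the coding of Maurey and Rosenthal
\cite{MR}, in the manner of \cite{GM} and \cite[Theorem 3.1]{OS}.

\begin{proof}[Proof of Theorem~\ref{thm:summing}]
Choose an integer $M\ge4/\varepsilon$, put $L=nM$, and choose $k_0$ with
$\delta_{k_0}\le L^{-2}$. For $k\ge k_0$ let $G_k$ be a countable dense subset
of $C_k^*$. Fix an injection $\sigma$ from the finite sequences in
$\bigcup_kG_k$, including the empty one, into $\{k_0,k_0+1,\dots\}$. Call
$(g_1,\dots,g_l)$ \emph{special} if $l\le L$ and
$g_i\in G_{\sigma(g_1,\dots,g_{i-1})}$ for each $i$. The norm
\[
\|x\|'=\max\Big\{\frac{\|x\|}L,\
\sup_{(g_1,\dots,g_l)\text{ special}}\Big|\sum_{i\le l}g_i(x)\Big|\Big\}
\]
lies between $\|x\|/L$ and $L\|x\|$.

Given a block basis, use Proposition~\ref{prop:system}(a),(b) to choose
inductively blocks $x_1<\dots<x_L$ of it and a special sequence
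$(f_1,\dots,f_L)$ with
\[
x_j\in C_{\sigma(f_1,\dots,f_{j-1})},\qquad|f_j(x_j)-1|\le L^{-2}.
\]
Let $x=\sum b_jx_j$, $\beta=\max_j|b_j|$ and $s=\max_l|\sum_{j\le l}b_j|$.

Suppose $(g_1,\dots,g_l)$ is special, and let $t\ge0$ be the length of its
longest common initial segment with $(f_j)$. As $\sigma$ is injective,
Proposition~\ref{prop:system}(c) gives $|g_i(x_j)|\le L^{-2}$ unless
$i=j\le t+1$. For $i\le t$ we have $g_i=f_i$, and $|g_{t+1}(x_{t+1})|\le1$ if
$t<l$. Therefore
\[
\Big|\sum_{i\le l}g_i(x)-\sum_{j\le t}b_j\Big|\le2\beta.
\]
The initial segments of $(f_j)$ are special, and $\|x\|/L\le\beta$. It follows
that $s-2\beta\le\|x\|'\le s+2\beta$.

Now let $z_i$ be the average of $x_{(i-1)M+1},\dots,x_{iM}$. For
$x=\sum_{i\le n}a_iz_i$ we have $s=\max_{l\le n}|\sum_{i\le l}a_i|$ and
$2\beta\le4s/M\le\varepsilon s$.
\end{proof}

\begin{remark}
The definition of $C_k$ and the proof of Proposition~\ref{prop:system}(a) are
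also valid for $p=1$. In that case Theorem~\ref{thm:sets}(b) gives
$\|x-y\|_1\ge2-12/k$ for $x\in C_k$, $y\in C_l$ and $k<l$. So, for large $k$,
the distance to $C_k$ is a Lipschitz function whose oscillation is nearly $2$ on
the sphere of every subspace of $\ell_1$. This fact and Theorem~\ref{thm:main}
are what \cite[Theorem 1.1]{OS} combines with the theorems of Milman \cite{Mi}
and Gowers \cite{Go} to characterize $c_0$-saturated spaces by oscillation
stability.

The sets $C_k$ are invariant under changes of sign. The sets built in \cite{OS}
are also invariant under spreading; we neither need nor claim this for ours.
The separate theorem of \cite{OS} on uniform homeomorphisms of spheres plays no
part here and is not reproved.
\end{remark}

\end{document}
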